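\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Theorem}[Proposition]{Theorem}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{MainTheorem}{Theorem}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\OO{\mathbb{O}}
\def\g{\mathfrak{g}}
\def\n{\mathfrak{n}}
\def\p{\mathfrak{p}}
\def\Sz{\mathcal{S}_0}
\def\K{\mathcal{K}}
\def\Sp{\mathrm{Sp}}
\def\spin{\mathrm{Spin}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\pr}{pr}

\title[$L^p$-cohomology of hyperbolic spaces]{$L^p$-cohomology of the quaternionic and octonionic hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
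For every degree and every $1<p<\infty$, we decide whether the $L^p$-cohomology of a quaternionic hyperbolic space, or of the octonionic hyperbolic plane, vanishes and whether it is Hausdorff. When it is Hausdorff, we identify it with the cohomology of a truncated Rumin complex on the boundary. The proof rests on a closed range theorem for invariant differential operators and on the representation theory of the isotropy groups $\Sp(n-1)\Sp(1)$ and $\spin(7)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete Riemannian manifold and $1<p<\infty$. The {\bf $L^p$-cohomology} $H^k_p(X)$ is the space of closed $p$-integrable $k$-forms, modulo those which have a $p$-integrable primitive. Its quotient topology is Hausdorff precisely when the latter forms constitute a closed subspace. If $X$ is a symmetric space of non-compact type, $H^k_p(X)$ is a quasi-isometry invariant and agrees with $H^k(\Gamma,\ell^p\Gamma)$ for every cocompact lattice $\Gamma$, see \cite{gromov, br20}.

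The problem of computing the $L^p$-cohomology of symmetric spaces goes back to Gromov \cite[Section 8]{gromov} and Pansu. The case $p=2$ was settled by Borel \cite{borel}. In rank one, the spaces in question are
\begin{displaymath}
\R H^n,\quad \C H^n,\quad \HH H^n,\quad \OO H^2 .
\end{displaymath}
Pansu computed their first cohomology \cite{pansu89}. The real hyperbolic spaces are understood in all degrees \cite{pansu08, br23}, and the complex ones have been treated in manuscripts of Pansu and in subsequent work of Bourdon and R\'emy.

For $\HH H^n$ and $\OO H^2$, the only further results known to us are those which follow from general theorems on homogeneous or pinched manifolds \cite{pansu99, pansu08, br20, br23}. These cover only part of the range of $k$ and $p$. In this paper we treat the whole range.

Write $\dim X=2m$ and let $Q$ be the homogeneous dimension of the boundary of $X$. We define finite sets $W_k$ and open intervals $I_k$ as follows. For $X=\HH H^n$, $n\geq 2$, we have $m=2n$, $Q=4n+2$, and we set
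\begin{displaymath}
\begin{array}{|c||c|c|c|c|} \hline
k & 0\leq k\leq n-1 & n\leq k\leq 2n-2 & 2n-1 & 2n\\ \hline
W_k & k & k,\ k+1 & 2n & 2n+2\\ \hline
I_k & (k-1,k) & (k-1,k+1) & (2n-1,2n) & (2n,2n+2)\\ \hline
\end{array}
\end{displaymath}
For $X=\OO H^2$ we have $m=8$, $Q=22$, and we set
\begin{displaymath}
\small
\begin{array}{|c||c|c|c|c|c|c|c|c|c|} \hline
k & 0&1&2&3&4&5&6&7&8\\ \hline
W_k & 0&1&2&4&5,6&6,7&8,9&10&12\\ \hline
I_k & \emptyset&(0,1)&(1,2)&(2,4)&(4,6)&(5,7)&(7,9)&(9,10)&(10,12)\\ \hline
\end{array}
\end{displaymath}
The remaining values are given by $W_{2m-1-k}=Q-W_k$ and $I_{2m-k}=Q-I_k$.

\begin{MainTheorem} \label{main_table}
Let $X=\HH H^n$ with $n\geq2$, or $X=\OO H^2$. Let $1<p<\infty$ and $1\leq k\leq 2m$.
\begin{enumerate}
\item $H^k_p(X)$ is Hausdorff if and only if $Q/p\notin W_{k-1}$.
\item $H^k_p(X)\neq0$ if and only if $Q/p\in I_k\cup W_{k-1}$.
\end{enumerate}
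\end{MainTheorem}

In the Hausdorff case, Proposition \ref{prop_boundary} describes $H^k_p(X)$ in terms of Besov spaces. We do not determine the reduced cohomology at the finitely many exponents where $H^k_p(X)$ is not Hausdorff, and we say nothing about higher rank.

Our method has points in common with the computation of the $\spin(9)$-invariant valuations by Bernig and Voide \cite{bv}. They reach the space of interest by cutting off a Rumin complex, and they analyse the terms of this complex by decomposing exterior powers of $\operatorname{Im}\OO\oplus\OO$ under $\spin(7)$. The same module is the tangent space of the boundary of $\OO H^2$. We cut the Rumin complex of the boundary according to weight, at the value $Q/p$.

Several ingredients of this reduction come from earlier work. Integration along the geodesics issuing from a boundary point, the resulting Besov spaces and the role of the number $Q/p$ are due to Pansu \cite{pansu99, pansu08}. The weights of the Rumin complex were used for the cohomology of Carnot groups by Pansu and Rumin \cite{pansu_rumin}. For $p=2$, related descriptions by means of Poisson transforms can be found in \cite{chj, gg}.

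For $\R H^n$ and $\C H^n$, each degree of the Rumin complex carries a single weight. A cut by weight is then a cut by degree, and the hypoellipticity of the complex gives closed ranges. In our two cases the cut may split a degree in two, and this argument breaks down. Our second result replaces it.

Let $G$ be $\Sp(n,1)$ or $\mathrm{F}_{4(-20)}$, and write the boundary of $X$ as $G/P=N\cup\{\infty\}$ with $N$ nilpotent. By a {\bf graded module} we mean a finite dimensional $P$-module $F=\bigoplus_wF_w$ on which the nilradical of $P$ acts trivially, and on whose summand $F_w$ the dilations act with the integer weight $w$. We denote by $\dot B^\sigma$ the homogeneous Besov space $\dot B^\sigma_{p,p}(N)$.

\begin{MainTheorem} \label{main_closed}
Let $T$ be a $G$-invariant differential operator between the bundles over $G/P$ associated with two graded modules $F,F'$. Then
\begin{displaymath}
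T:\bigoplus_wF_w\otimes\dot B^{t-w}\longrightarrow\bigoplus_wF'_w\otimes\dot B^{t-w}
\end{displaymath}
has closed range for all $t\in\R$ and $1<p<\infty$.
\end{MainTheorem}

No ellipticity of any kind is assumed here.

\section{Forms and weights} \label{sec_weights}

Write $P=MAN^+$ and $\g=\n\oplus\p$. The Lie algebra $\n=\n_1\oplus\n_2$ of $N$ is $\HH^{n-1}\oplus\operatorname{Im}\HH$ or $\OO\oplus\operatorname{Im}\OO$. It has dimension $2m-1$, and $Q=\dim\n_1+2\dim\n_2$. The group $A$ acts by the dilations $\delta_r$, which multiply $\n_j$ by $r^j$. The group $M$ is $\Sp(n-1)\Sp(1)$ or $\spin(7)$. It is connected and acts transitively on the unit spheres of $\n_1$ and $\n_2$. Moreover, $[Y,\n_1]=\n_2$ for all $Y\in\n_1\setminus\{0\}$. In horospherical coordinates,
\begin{displaymath}
X=N\times\R,\qquad g_X=ds^2+e^{2s}g_1+e^{4s}g_2,
\end{displaymath}
where $g_j$ is an $M$-invariant scalar product on $\n_j$.

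Forms and modules have complex coefficients. We identify the enveloping algebra $U(\n)$ with the left invariant differential operators on $N$, and grade it by giving $\n_j$ degree $j$. Covectors in $\n_j^*$ have {\bf weight} $j$, and this grades $\Lambda\n^*$. If $F,F'$ are graded by weights, an element of $U(\n)\otimes\Hom(F,F')$ is called {\bf homogeneous} if its component from $F_w$ to $F'_{w'}$ has degree $w'-w$.

The exterior derivative of $N$ is homogeneous. We have $d_N=d_0+d_1+d_2$, where $d_0$ is algebraic and $d_1=\sum_a\theta^a\wedge X_a$ for an orthonormal basis $X_a$ of $\n_1$ with dual basis $\theta^a$. Put
\begin{displaymath}
E=\ker d_0\cap\ker d_0^*\subset\Lambda\n^*,
\end{displaymath}
the adjoint being Kostant's codifferential. Let $E^k_w$ be the part of $E$ of degree $k$ and weight $w$.

\begin{Theorem}[\cite{rumin, css, cd}] \label{thm_rumin}
There is a homogeneous differential $D$ from $E^k$ to $E^{k+1}$ with the following properties.
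\begin{enumerate}
\item $(E,D)$ and $(\Lambda\n^*,d_N)$ are homotopy equivalent, with homogeneous maps and homotopies.
\item $D$ strictly increases the weight. Its part of degree one is the orthogonal projection of $d_1$ to $E$.
\item $D$ is the restriction to $N$ of a $G$-invariant differential operator between the bundles associated with the graded modules $E^k$.
\end{enumerate}
\end{Theorem}

The forms of weight $>t$ make up a subcomplex $E_{>t}$. We denote the quotient complex by $E_{\leq t}$. The differentials of both complexes are $G$-invariant.

\begin{Proposition} \label{prop_weights}
The set of weights of $E^k$ is $W_k$.
\end{Proposition}

\begin{proof}
The root system of $\g_\C$ is $C_{n+1}$ or $F_4$, and $\g$ is graded by the coroot of the highest short root $\beta$. Let $\varrho$ be half the sum of the positive roots. By Kostant's theorem \cite{kostant61}, $E$ is a sum of irreducible $MA$-modules $E(\gamma)$, one for each short root $\gamma$. To describe $E(\gamma)$, let $y$ be the shortest element of the Weyl group with $y\gamma=\beta$. The product of the root covectors belonging to the positive roots which $y^{-1}$ makes negative is an extremal vector of $E(\gamma)$. The degree is the length of $y$, the weight is $Q/2-\langle\varrho,\gamma^\vee\rangle$, and the highest weight for $M$ is the restriction of $y\varrho-\varrho$.

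If $\gamma>0$, the degree equals the height of $\beta$ minus the height of $\gamma$. The negative roots give the Hodge duals, whence $W_{2m-1-k}=Q-W_k$.

For $C_{n+1}$ we have $\beta=e_1+e_2$ and $\varrho=(n+1,\ldots,1)$. The root $e_i+e_j$, $i<j$, has degree and weight $i+j-3$, which ranges from $0$ to $2n-2$. The root $e_i-e_j$ has degree $k=2n+i-j$, which ranges from $n$ to $2n-1$, and weight $k+1$.

For $F_4$, write $\gamma=c_1c_2c_3c_4$ in terms of the simple roots, the first two being long. The degree is $8-\sum c_i$ and the weight is $11-2c_1-2c_2-c_3-c_4$. We obtain the following table.
\begin{displaymath}
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c|c|c|c||c|c|c|c|} \hline
\gamma&k&w&\spin(7)\text{-type}&\gamma&k&w&\spin(7)\text{-type}\\ \hline
1232&0&0&[0,0,0]&1110&5&6&[3,0,0]\\
1231&1&1&[\frac12,\frac12,\frac12]&0111&5&7&[\frac52,\frac32,\frac12]\\
1221&2&2&[1,1,0]&0110&6&8&[3,1,0]\\
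1121&3&4&[2,1,0]&0011&6&9&[\frac52,\frac32,\frac32]\\
1111&4&5&[\frac52,\frac12,\frac12]&0010&7&10&[3,1,1]\\
0121&4&6&[2,2,0]&0001&7&10&[2,2,2]\\ \hline
\end{array}
\end{displaymath}
The twelve modules can be located, in the column $i=k$, in the decomposition of $\Lambda^i(\operatorname{Im}\OO\oplus\OO)$ given in \cite[Section 4]{bv}.
\end{proof}

\section{Passing to the boundary} \label{sec_boundary}

We start with some standard harmonic analysis on $N$, for which we refer to \cite{hulanicki, cggp, fm}.

Let $\Sz$ be the space of Schwartz functions on $N$ all of whose moments vanish. Its dual $\Sz'$ is the space of tempered distributions modulo polynomials. Put $\psi_s(x)=e^{Qs}\psi(\delta_{e^s}x)$. For $\psi,\psi'\in\Sz$ and every $j$,
\begin{equation} \label{eq_orth}
\|\psi_s*\psi'_u\|_{L^1}\leq C_je^{-j|s-u|}.
\end{equation}

Let $\Delta=-\sum X_a^2$. Fix $\mu\in C_c^\infty(\R)$ with $\mu=1$ near $0$. Then $\mu(\Delta)g=g*\Phi$ for a Schwartz function $\Phi$ which has the same moments as the Dirac mass. We have $\partial_s\Phi_s=\varphi_s$ with $\varphi\in\Sz$, and
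\begin{displaymath}
g=\int_\R g*\varphi_s\,ds,\qquad g\in\Sz'.
\end{displaymath}
The {\bf Besov space} $\dot B^\sigma$ is the Banach space of all $g\in\Sz'$ such that $e^{\sigma s}\|g*\varphi_s\|_p$ belongs to $L^p(ds)$. By \eqref{eq_orth}, the Besov norm also controls the corresponding quantity formed with any $\psi\in\Sz$ in place of $\varphi$.

Let $\K^j$ be the space of operators $g\mapsto\int e^{js}g*\psi_s\,ds$ with $\psi\in\Sz$. They act on $\Sz$ and $\Sz'$ and map $\dot B^\sigma$ continuously to $\dot B^{\sigma-j}$. We have $\K^i\K^j\subset\K^{i+j}$, and $\K^j$ contains $\Delta^{j/2}$ as well as the elements of $U(\n)$ of degree $j$. The space $\K^0$ is the Fr\'echet $*$-algebra of homogeneous singular integral operators with kernel smooth off the origin. It acts faithfully and continuously on $L^2(N)$.

Next, let $V_\sigma$ be the Fr\'echet space of smooth functions $f$ on $N\times\R$ such that
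\begin{displaymath}
e^{(\sigma-|u|)s}\,\|u\,\partial_s^jf(s)\|_p\in L^p(ds)
\end{displaymath}
for all $j\geq0$ and all $u\in U(\n)$ of pure degree $|u|$. These functions of $s$ then tend to zero at $\pm\infty$. The operator $u$ maps $V_\sigma$ to $V_{\sigma-|u|}$. Set $C_\sigma=V_\sigma/\partial_sV_\sigma$.

\begin{Lemma} \label{lemma_ds}
\begin{enumerate}
\item $\partial_s$ is injective on $V_\sigma$. If $\sigma<0$, it has a continuous inverse, so that $C_\sigma=0$.
\item The formula $(\Gamma g)(s)=g*\varphi_s$ induces maps $\bar\Gamma:\dot B^\sigma\to C_\sigma$ which commute with $U(\n)$.
\item $\bar\Gamma$ is injective for $\sigma\geq0$. For $\sigma>0$ it is bijective, and its inverse is induced by the continuous map $J:V_\sigma\to\dot B^\sigma$, $Jf=\int f(s)\,ds$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Injectivity holds because $e^{\sigma s}\notin L^p(\R)$. If $f\in V_\sigma$ and $|u|>\sigma$, Young's inequality gives
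\begin{equation} \label{eq_young}
e^{(\sigma-|u|)s}\int_{-\infty}^s\|uf(s')\|_p\,ds'\in L^p(ds).
\end{equation}
For $\sigma<0$ this applies to all $u$, and $\int_{-\infty}^sf$ is the required primitive.

(2) Each $u\,\partial_s^j\Gamma g$ has the form $e^{|u|s}g*\psi_s$ with $\psi\in\Sz$. Hence $\Gamma g\in V_\sigma$. Let $\tilde X_a$ be the right invariant field which agrees with $X_a$ at the origin, so that $(X_ag)*\psi=g*\tilde X_a\psi$. The function $\psi=X_a\Phi-\tilde X_a\Phi$ lies in $\Sz$, since $\Phi$ has the moments of the Dirac mass. Therefore
\begin{displaymath}
X_a\Gamma g-\Gamma X_ag=\partial_s\left(e^sg*\psi_s\right)\in\partial_sV_{\sigma-1}.
\end{displaymath}

(3) Let $\sigma\geq0$, $F\in V_\sigma$ and $\psi\in\Sz$. Clearly $\langle F(s),\psi\rangle\to0$ as $s\to+\infty$. Writing $\psi=\Delta^j\psi'$ with $2j>\sigma$, we see that the same holds as $s\to-\infty$. Thus $\int\partial_sF\,ds=0$ in $\Sz'$. Since $\int\Gamma g\,ds=g$, the map $\bar\Gamma$ is injective.

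Now let $\sigma>0$, $2j>\sigma$ and $f\in V_\sigma$. The norm $\|f(s)*\varphi_r\|_p$ is bounded by a constant times each of $\|f(s)\|_p$ and $e^{-2jr}\|\Delta^jf(s)\|_p$. Hence
\begin{displaymath}
e^{\sigma r}\|Jf*\varphi_r\|_p\leq\int_\R\min\left\{e^{\sigma(r-s)},e^{(\sigma-2j)(r-s)}\right\}\nu(s)\,ds,
\end{displaymath}
where the $L^p$-norm of $\nu$ is controlled by a seminorm of $f$. So $J$ is continuous.

It remains to show that $Jf=0$ implies $f\in\partial_sV_\sigma$. Put $F(s)=-\int_s^\infty f$. Then $e^{\sigma s}\|F(s)\|_p\in L^p(ds)$. For $|u|>\sigma$, the difference $uF(s)-\int_{-\infty}^suf$ is a polynomial, because $Jf=0$. It is also a sum of derivatives of $L^p$-functions, so it vanishes. Now \eqref{eq_young} gives the required bound on $uF$ for $|u|>\sigma$. The bounds for $0<|u|\leq\sigma$ follow from the interpolation inequality for derivatives, applied at the scale $e^{-s}$. Hence $F\in V_\sigma$.
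\end{proof}

For a graded space $F$ we write $F\otimes V[t]=\bigoplus_wF_w\otimes V_{t-w}$, and similarly with $C$ or $\dot B$ in place of $V$. Homogeneous operators act between these spaces.

\begin{Proposition} \label{prop_boundary}
Let $t=Q/p$.
\begin{enumerate}
\item If $t\notin W_{k-1}$, there is a continuous linear bijection
\begin{displaymath}
H^k_p(X)\longrightarrow H^{k-1}\left(E_{\leq t}\otimes\dot B[t],D\right).
\end{displaymath}
\item If $t\in W_{k-1}$, then $H^k_p(X)$ is not Hausdorff. In particular it is not zero.
\end{enumerate}
\end{Proposition}

\begin{proof}
Identify $X$ with the group $NA$. Right translations commute with $d$ and are bounded on $L^p$-forms. Averaging them against a test function gives a chain map into the subcomplex $\Omega$ of forms whose left invariant derivatives of all orders lie in $L^p$. By Cartan's formula, this map is homotopic to the identity, and the homotopy is continuous on both complexes. So $\Omega$ computes $H^*_p(X)$ together with its topology.

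The left invariant fields on $NA$ are spanned by $\partial_s$ and $e^{-js}\n_j$. An invariant form on $N$ of weight $w$ has length proportional to $e^{-ws}$, and the volume element is $e^{Qs}dx\,ds$. Hence $\Omega$ consists of the forms $\alpha+ds\wedge\beta$ with $\alpha,\beta\in\Lambda\n^*\otimes V[t]$. The operators in Theorem \ref{thm_rumin} commute with $\partial_s$. We may therefore replace $\Omega$ by the complex of pairs
\begin{displaymath}
(\alpha,\beta)\in(E^k\oplus E^{k-1})\otimes V[t],\qquad d(\alpha,\beta)=(D\alpha,\partial_s\alpha-D\beta).
\end{displaymath}
As $\partial_s$ is injective, $(\alpha,\beta)\mapsto\beta$ induces an isomorphism
\begin{equation} \label{eq_cone}
H^k_p(X)\cong H^{k-1}(E\otimes C[t]).
\end{equation}

(1) By Lemma \ref{lemma_ds}, $\bar\Gamma$ is a chain map $E_{\leq t}\otimes\dot B[t]\to E\otimes C[t]$. It is injective in all degrees and bijective except in weight $t$. This weight does not occur in degree $k-1$, and in both complexes the differential vanishes on it. Hence $\bar\Gamma$ induces an isomorphism in degree $k-1$. The inverse, composed with \eqref{eq_cone}, is given by applying $J$ to the components of $\beta$ of weight $<t$, so it is continuous.

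(2) Fix non-zero $\theta\in E^{k-1}_t$ and $\psi\in\Sz$. Consider smooth functions $c(s)$, supported in $[0,\infty)$, with all derivatives in $L^p$. Put $\beta_c=c(s)\,\theta\otimes\psi$. Since $D\beta_c$ has weights $>t$, the pair $z_c=(\partial_s^{-1}D\beta_c,\beta_c)$ is a cocycle which depends continuously on $c$. If $c$ has compact support and integral zero, $z_c$ is exact by \eqref{eq_cone}. Such $c$ are dense because $p>1$. So every $z_c$ is a limit of exact cocycles.

Take $c(s)=1/s$ for $s\geq1$, and suppose that $\beta_c=\partial_s\alpha'-D\beta'$. Pair this equation with $\theta\otimes\psi$ and integrate over $0\leq s\leq S$. The left hand side grows like $\log S$. The contribution of $\alpha'$ is bounded, since its component of weight $t$ has coefficients in $V_0$. The contribution of $\beta'$ is bounded as well: after an integration by parts on $N$ it involves only the components of weight $<t$, whose $L^p$-norms decay exponentially as $s\to\infty$. Hence $z_c$ is not exact.
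\end{proof}

\section{Invariant operators have closed range} \label{sec_closed}

For a real covector $\xi\in\n_1^*$, let $\chi_\xi$ be the character of $U(\n)$ which equals $i\xi$ on $\n_1$ and vanishes on $\n_2$. If $L$ is a finitely generated $U(\n)$-module, put $L_\xi=\C_{\chi_\xi}\otimes_{U(\n)}L$. Let $\rk L$ be the generic rank of $\gr L$ over the symmetric algebra $S(\n)$, for a good filtration of $L$ with respect to the order of differential operators. This number is independent of the filtration and additive in short exact sequences.

For a graded module $F$, the generalized Verma module
\begin{displaymath}
\mathcal M(F)=U(\g)\otimes_{U(\p)}F^*=U(\n)\otimes F^*
\end{displaymath}
has rank $\dim F$. The following lemma is a form of the exactness of the Whittaker functor, which is due to Kostant \cite{kostant78} and Lynch \cite{lynch}. We include a direct proof.

\begin{Lemma} \label{lemma_rank}
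If $L$ is a $\g$-subquotient of $\mathcal M(F)$ and $\xi\neq0$, then $\dim L_\xi\leq\rk L$.
\end{Lemma}

\begin{proof}
The connected group $P$ acts locally finitely on $L$. Choose a finite dimensional $P$-stable subspace $L_0$ generating $L$ over $U(\n)$, and filter $L$ by $U_j(\n)L_0=U_j(\g)L_0$, where $j$ denotes the order. Then $\gr L$ is a $P$-equivariant finitely generated module over $S(\g/\p)=S(\n)$. The dimension of its fibres is thus constant along the $P$-orbits in $(\g/\p)^*$.

The Killing form identifies $(\g/\p)^*$ with $\n^+$, and $\xi$ with a non-zero element $e\in\n_1^+$. By the properties recalled in Section \ref{sec_weights},
\begin{displaymath}
[\p,e]=[\mathfrak m\oplus\mathfrak a,e]+[\n_1^+,e]=\n_1^+\oplus\n_2^+.
\end{displaymath}
So the orbit of $\xi$ is open, and the fibre of $\gr L$ at $\xi$ has dimension $\rk L$. As this holds for all real $\xi\neq0$, the $S(\n_1)$-module $\gr L/\n_2\gr L$ has generic rank $\rk L$.

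The module $\gr(L/\n_2L)$ is a quotient of $\gr L/\n_2\gr L$. Hence the generic rank of $L/\n_2L$ over $S(\n_1)$ is at most $\rk L$. Finally, $L_\xi$ is the fibre of $L/\n_2L$ at $i\xi$. Its dimension is the same for all real $\xi\neq0$, by $MA$-equivariance. These points are Zariski dense, so $\dim L_\xi$ is the generic rank of $L/\n_2L$.
\end{proof}

From now on, $T$ is an operator as in Theorem \ref{main_closed}. Its restriction to $N$ is a homogeneous element of $U(\n)\otimes\Hom(F,F')$.

\begin{Lemma} \label{lemma_symbol}
There are a finite dimensional graded space $F''$ and a homogeneous $T'\in U(\n)\otimes\Hom(F',F'')$ such that $T'T=0$ and $\ker\chi_\xi(T')=\im\chi_\xi(T)$ for all $\xi\neq0$.
\end{Lemma}

\begin{proof}
Acting on the duals of the spaces of infinite jets at the origin, $T$ induces a homomorphism of $\g$-modules $\tau:\mathcal M(F')\to\mathcal M(F)$. The map $\tau_\xi$ is the transpose of $\chi_\xi(T)$. Let $L$ be the image of $\tau$ and $L'$ its cokernel. The sequence $L_\xi\to F^*\to L'_\xi\to0$ is exact, and Lemma \ref{lemma_rank} gives
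\begin{displaymath}
\dim L_\xi+\dim L'_\xi\leq\rk L+\rk L'=\dim F.
\end{displaymath}
Hence $L_\xi\to F^*$ is injective.

Since $U(\n)$ is noetherian, $\ker\tau$ has finitely many homogeneous generators. They define $T'$, together with an exact sequence
\begin{displaymath}
U(\n)\otimes F''^*\to\mathcal M(F')\to L\to0.
\end{displaymath}
By right exactness of the tensor product and the injectivity just shown, $F''^*\to F'^*\to F^*$ is exact at each $\xi\neq0$.
\end{proof}

If $T$ has components $T_{w'w}$, let $\hat T$ be the matrix with entries
\begin{displaymath}
\Delta^{-w'/2}\,T_{w'w}\,\Delta^{w/2}\in\K^0\otimes\Hom(F_w,F'_{w'}).
\end{displaymath}
The isomorphisms $\Delta^{-w/2}:\dot B^{t-w}\to\dot B^t$ transform $T$ into $\hat T$. We use $M$-invariant scalar products for which the weight spaces are orthogonal.

\begin{Proposition} \label{prop_inverse}
The operator $\hat T$ has closed range on $L^2(N)\otimes F$, and its Moore--Penrose inverse $\hat T^\dagger$ has entries in $\K^0$.
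\end{Proposition}

\begin{proof}
For $\lambda\in\n_2^*\setminus\{0\}$, let $\pi_\lambda$ be the Schr\"odinger representation of $N$ with central character $\lambda$. It sends $\n_1$ to position and momentum operators, $\n_2$ to scalars, and $\Delta$ to a harmonic oscillator. Hence $\pi_\lambda(\hat T)$ and $\pi_\lambda(\hat T')$ are operators of order zero in Shubin's calculus \cite[Chapter IV]{shubin}. Their principal symbols on the unit sphere of the phase space $\n_1^*$ are $\chi_\xi(T)$ and $\chi_\xi(T')$.

By Lemma \ref{lemma_symbol}, the operator $\pi_\lambda(\hat T\hat T^*+\hat T'^*\hat T')$ is elliptic, and thus Fredholm. Its two summands are non-negative and have product zero. It follows that the spectrum of $\pi_\lambda(\hat T\hat T^*)$ misses some interval $(0,\varepsilon)$.

The group $MA$ commutes with $\hat T$ and acts transitively on $\n_2^*\setminus\{0\}$. So the operators $\pi_\lambda(\hat T\hat T^*)$ are unitarily equivalent to each other. By the Plancherel theorem, the spectrum of $\hat T\hat T^*$ on $L^2$ misses $(0,\varepsilon)$, and $\hat T$ has closed range.

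By a theorem of Christ and Geller \cite{cg}, see also \cite{cggp}, a square matrix over $\K^0$ which is invertible on $L^2$ has an inverse with entries in $\K^0$. The invertible matrices therefore form an open subset of a Fr\'echet algebra. Inversion is then continuous, and the algebra is stable under holomorphic functional calculus. It remains to note that $\hat T^\dagger=\hat T^*h(\hat T\hat T^*)$, where $h(z)=0$ near $0$ and $h(z)=1/z$ near the rest of the spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_closed}]
We have $\hat T\hat T^\dagger\hat T=\hat T$ over $\K^0$. Hence $\hat T\hat T^\dagger$ is a bounded projection of $F'\otimes\dot B^t$ onto the range of $\hat T$.
\end{proof}

\begin{Corollary} \label{cor_hodge}
The cohomology of $E_{\leq t}\otimes\dot B[t]$ is Hausdorff. It vanishes in degree $k-1$ if and only if
\begin{displaymath}
\mathcal H^k(t):=H^k(E_{>t}\otimes\Sz')
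\end{displaymath}
vanishes. This is the case if the formal adjoint of $D:E^{k-2}_{\leq t}\to E^{k-1}_{\leq t}$ is injective on $E^{k-1}_{\leq t}\otimes\Sz$.
\end{Corollary}

\begin{proof}
Let $D$ denote the differential of $E_{\leq t}$, and set $\Pi=1-\hat D\hat D^\dagger-\hat D^\dagger\hat D$. On $L^2$, this is the orthogonal projection onto $\ker\hat D\cap\ker\hat D^*$. So $\hat D\Pi$, $\Pi\hat D$ and $\hat D^*\Pi$ vanish as matrices over $\K^0$. With coefficients in $\dot B^t$ or in $\Sz'$, the exact forms are therefore the closed forms annihilated by $\Pi$, and the cohomology is the range of $\Pi$.

In particular, the cohomology with Besov coefficients is Hausdorff. For both kinds of coefficients, it vanishes in degree $k-1$ exactly when $\Pi=0$ in that degree. As $\Pi$ preserves $\Sz$ and $\hat D^*\Pi=0$, the injectivity condition forces $\Pi=0$.

The de Rham complexes of $N$ with tempered and with polynomial coefficients are both resolutions of $\C$. By Theorem \ref{thm_rumin}, $E\otimes\Sz'$ is thus acyclic, and $H^{k-1}(E_{\leq t}\otimes\Sz')\cong\mathcal H^k(t)$.
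\end{proof}

\section{Cohomology of the truncated complex} \label{sec_computation}

To compute $\mathcal H^k(t)$ we need two lemmas. The first produces closed forms of a single weight.

\begin{Lemma} \label{lemma_closed}
Let $1\leq k\leq m$ and $w\in W_k$. Then $D$ has a non-zero kernel on $E^k_w\otimes\Sz'$.
\end{Lemma}

\begin{proof}
Let $c\in E^k_w$ be a non-zero constant section over $N$. It is closed, because $D$ has no part of degree zero.

If $k\geq m-1$, then $E^k=E^k_w$. The complex with polynomial coefficients is exact in degree $k$, so $c$ is exact and $D$ is not zero on $E^{k-1}$. Its image in $E^k\otimes\Sz'$ is then non-zero and consists of closed forms.

Let $k\leq m-2$. The non-trivial element of the restricted Weyl group exchanges $0$ and $\infty$ and inverts the dilations. It transforms $c$ into a non-zero smooth section $\kappa$ over $N\setminus\{0\}$ with $D\kappa=0$. From $\delta_r^*c=r^wc$ we get $\delta_r^*\kappa=r^{-w}\kappa$, which means that the coefficients of $\kappa$ are homogeneous of degree $-2w$.

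All weights of $E^k$ and $E^{k+1}$ lie in $(0,Q/2)$. Hence $\kappa$ is locally integrable and tempered, and it is not a polynomial. The component of weight $w'$ of the distribution $D\kappa$ is supported at the origin and homogeneous of degree $-w-w'>-Q$. So it vanishes.
\end{proof}

The second lemma deals with three special components. It uses Weitzenb\"ock identities of the kind studied by Semmelmann and Weingart \cite{sw}.

\begin{Lemma} \label{lemma_weitzenboeck}
Let $(U',U)$ be one of the following pairs of components of $E$:
\begin{enumerate}
\item[(a)] $U'=E(e_{n-1}+e_{n+1})$ and $U=E(e_n+e_{n+1})=E^{2n-2}_{2n-2}$, for $\HH H^n$;
\item[(b)] $U'=E^4_5$ and $U=E^5_6$, for $\OO H^2$;
\item[(c)] $U'=E^5_7$ and $U=E^6_8$, for $\OO H^2$.
\end{enumerate}
Then the formal adjoint of the component of $D$ from $U'$ to $U$ is injective on $U\otimes\Sz$.
\end{Lemma}

\begin{proof}
In each case the two short roots differ by a simple root, and the weights differ by one. By Kostant's description, an extremal vector of $U$ is the product of an extremal vector of $U'$ and a covector of weight one. The component in question is therefore a non-zero operator of the first order, by Theorem \ref{thm_rumin}.

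The decomposition $\n_1\otimes U=\bigoplus_jU_j$ into irreducible $M$-modules is multiplicity free, as will be seen below. Let $\pr_j$ be the projections. For $f\in U\otimes\Sz$ put
\begin{displaymath}
\nabla f=\sum_aX_a\otimes X_af,\qquad\nu_j=\|\pr_j\nabla f\|_{L^2}^2.
\end{displaymath}
The adjoint annihilates $f$ exactly when $\nu_j=0$ for the summand $U_j\cong U'$. We have to show that all $\nu_j$ vanish in that case.

In all three cases, $\Hom_M(\n_2\otimes U,U)=0$. In case (a), the module $U$ has highest weight $(2,\ldots,2)$ for $\Sp(n-1)$ and is trivial for $\Sp(1)$, while $\n_2$ is the adjoint module of $\Sp(1)$. In cases (b) and (c), $\n_2$ is the vector representation of $\spin(7)$ and the highest weight of $U$ ends in $0$.

Write an invariant endomorphism $R=\sum r_j\pr_j$ of $\n_1\otimes U$ as a matrix with entries $R_{ab}\in\End U$. Call it {\bf skew} if $R_{ab}=-R_{ba}$. For skew $R$, integration by parts gives
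\begin{equation} \label{eq_weitz}
\sum_jr_j\nu_j=-\frac12\sum_{a,b}\left\langle R_{ab}[X_a,X_b]f,f\right\rangle=0,
\end{equation}
since $\sum R_{ab}\otimes[X_a,X_b]$ is an invariant element of $\End U\otimes\n_2$. One skew element is $B=-\sum Y_i\otimes Y_i$, where $Y_i$ runs through an orthonormal basis of $\mathfrak m$. It is hermitian, traceless and not zero.

\emph{Cases (a) and (b).} Here $\n_1\otimes U$ has two summands. In case (a) they have the highest weights $(3,2,\ldots,2)$ and $(2,\ldots,2,1)$ for $\Sp(n-1)$, and $\Sp(1)$ acts by its standard representation. In case (b) they are $[\frac72,\frac12,\frac12]$ and $[\frac52,\frac12,\frac12]$. The two eigenvalues of $B$ have opposite signs. By \eqref{eq_weitz}, $\nu_1$ and $\nu_2$ vanish simultaneously.

\emph{Case (c).} We normalize Casimir eigenvalues by giving the long roots the squared length $2$. They equal $28$ on $U=[3,1,0]$ and $\frac{21}4$ on $\n_1$. The eigenvalue $b_j$ of $B$ on $U_j$ is obtained by subtracting these two numbers from the Casimir eigenvalue of $U_j$ and dividing by two. This gives
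\begin{displaymath}
\renewcommand{\arraystretch}{1.2}
\begin{array}{|c||c|c|c|c|} \hline
j&1&2&3&4\\ \hline
U_j&[\frac72,\frac32,\frac12]&[\frac72,\frac12,\frac12]&[\frac52,\frac32,\frac12]&[\frac52,\frac12,\frac12]\\ \hline
\dim U_j&1512&448&512&168\\ \hline
b_j&2&-\frac12&-\frac72&-6\\ \hline
\end{array}
\end{displaymath}
and $U'\cong U_3$.

The multiplicity of the adjoint module in $\End U$ is the number of non-zero Dynkin labels of $U$, which is two. Since $\mathfrak m\subset\Lambda^2\n_1$, there are two independent skew elements. By \eqref{eq_weitz}, the vector $(\nu_j)$ lies in their common annihilator $\mathcal A\subset\C^4$, which has dimension two.

For a real unit vector $\xi\in\n_1$ and $v\in U$, the vector with entries $|\pr_j(\xi\otimes v)|^2$ also lies in $\mathcal A$. Summing over orthonormal bases, we find $(1512,448,512,168)\in\mathcal A$.

To obtain a second element, recall that the stabilizer of $\xi$ is $\mathrm G_2$. Restricting the highest weight $2\omega_1+\omega_2$ shows that $U$ contains the irreducible $\mathrm G_2$-module of dimension $189$, whose Casimir eigenvalue is $\frac{64}3$. Let $v$ be a unit vector in this module and put $x_j=|\pr_j(\xi\otimes v)|^2$. Then $x_4=0$, because $189>168$.

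The map $Y\mapsto Y\xi$ vanishes on $\g_2$. On the irreducible $7$-dimensional complement of $\g_2$ in $\mathfrak m$, it multiplies squared lengths by $\frac17\cdot\frac{21}4=\frac34$. Hence
\begin{displaymath}
\sum x_j=1,\qquad\sum b_jx_j=0,\qquad\sum b_j^2x_j=|B(\xi\otimes v)|^2=\tfrac34\left(28-\tfrac{64}3\right)=5.
\end{displaymath}
The solution is $(x_j)=\frac1{165}(81,44,40,0)$. Consequently,
\begin{displaymath}
(\nu_1,\nu_2,\nu_3,\nu_4)=a\,(1512,448,512,168)+b\,(81,44,40,0)
\end{displaymath}
with $a=\nu_4/168\geq0$. If $\nu_3=0$, then $b=-\frac{64}5a$ and $\nu_2=-\frac{576}5a$. Since $\nu_2\geq0$, we get $a=b=0$.
\end{proof}

\begin{Proposition} \label{prop_intervals}
Let $0<t\leq Q/2$, and suppose that $t$ is not a weight of $E$. Then $\mathcal H^k(t)\neq0$ if and only if $t\in I_k$.
\end{Proposition}

\begin{proof}
If $t>\max W_k$, then $E^k_{>t}=0$. If $t<\min W_{k-1}$, then $E^{k-1}_{\leq t}=0$. In both cases $\mathcal H^k(t)=0$. This settles all $k>m$. For $k\leq m$, the tables show that only the following cases with $t\notin I_k$ remain:
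\begin{enumerate}
\item[(a)] $X=\HH H^n$, $k=2n-1$, $2n-2<t<2n-1$;
\item[(b)] $X=\OO H^2$, $k=6$, $6<t<7$;
\item[(c)] $X=\OO H^2$, $k=7$, $8<t<9$.
\end{enumerate}
In each of them, $E^{k-1}_{\leq t}$ is the module $U$ of Lemma \ref{lemma_weitzenboeck}. So $\mathcal H^k(t)=0$ by Corollary \ref{cor_hodge}.

Now let $t\in I_k$, and let $w$ be the smallest element of $W_k$ exceeding $t$. By the tables, $w$ exists and $W_{k-1}$ does not meet $(t,w)$. Since $D$ strictly increases the weight, an exact form of degree $k$ in $E_{>t}\otimes\Sz'$ has no component of weight $w$. The closed form provided by Lemma \ref{lemma_closed} is therefore not exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main_table}]
Put $t=Q/p$. Statement (1) follows from Proposition \ref{prop_boundary} and Corollary \ref{cor_hodge}. By the open mapping theorem, the bijection in Proposition \ref{prop_boundary} is then an isomorphism of Banach spaces. The same two results show that $H^k_p(X)\neq0$ if $t\in W_{k-1}$, and that otherwise $H^k_p(X)\neq0$ is equivalent to $\mathcal H^k(t)\neq0$.

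Suppose first that $t$ is not a weight of $E$. If $p\geq2$, statement (2) is Proposition \ref{prop_intervals}. If $p<2$, let $p'$ be the conjugate exponent, so that $Q/p'=Q-t$. The spaces $H^k_p(X)$ and $H^{2m-k}_{p'}(X)$ are Hausdorff, and hence dual to each other by Poincar\'e duality for reduced $L^p$-cohomology \cite{gt}. Statement (2) follows from $I_{2m-k}=Q-I_k$.

Finally, let $t$ be a weight of $E$ with $t\notin W_{k-1}$. For small $\varepsilon>0$ we have $\mathcal H^k(t)=\mathcal H^k(t+\varepsilon)$, and by the previous case this is non-zero exactly when $t+\varepsilon\in I_k$. The left endpoint of $I_k$ belongs to $W_{k-1}$, so this condition is equivalent to $t\in I_k$.
\end{proof}

\subsection*{Examples}

\begin{enumerate}
\item \textbf{The quaternionic hyperbolic plane.} Here $Q=10$, and
\begin{displaymath}
H^3_p(\HH H^2)\neq0\iff p\in\left(\tfrac52,\tfrac{10}3\right]\cup\{5\}.
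\end{displaymath}
So the set of exponents for which a given degree carries cohomology can have an isolated point. For general $n$, the same happens in degree $2n-1$ at $p=\frac{2n+1}{n-1}$.

\item \textbf{Higher quaternionic dimensions.} Let $n\leq k\leq2n-3$ and $\frac{4n+2}{k+1}<p<\frac{4n+2}k$. Then the $L^p$-cohomology of $\HH H^n$ is Hausdorff, and it is non-zero in exactly two degrees, namely $k$ and $k+1$.

\item \textbf{The octonionic hyperbolic plane.} For $\frac{11}3<p<\frac{22}5$, the cohomology is Hausdorff and non-zero exactly in degrees $4$ and $5$. Moreover,
\begin{align*}
H^6_p(\OO H^2)\neq0&\iff p\in\left(\tfrac{22}9,\tfrac{22}7\right]\cup\left\{\tfrac{11}3\right\},\\
H^7_p(\OO H^2)\neq0&\iff p\in\left(\tfrac{11}5,\tfrac{22}9\right]\cup\left\{\tfrac{11}4\right\}.
\end{align*}
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{bv}
Andreas Bernig and Floriane Voide.
\newblock $\spin(9)$-invariant valuations on the octonionic plane.
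\newblock {\em Israel J. Math.}, 214:831--855, 2016.

\bibitem{borel}
Armand Borel.
\newblock The $L^2$-cohomology of negatively curved Riemannian symmetric spaces.
\newblock {\em Ann. Acad. Sci. Fenn. Ser. A I Math.}, 10:95--105, 1985.

\bibitem{br20}
Marc Bourdon and Bertrand R\'emy.
\newblock Quasi-isometric invariance of continuous group $L^p$-cohomology, and first applications to vanishings.
\newblock {\em Ann. H. Lebesgue}, 3:1291--1326, 2020.

\bibitem{br23}
Marc Bourdon and Bertrand R\'emy.
\newblock Non-vanishing for group $L^p$-cohomology of solvable and semisimple Lie groups.
\newblock {\em J. \'Ec. polytech. Math.}, 10:771--814, 2023.

\bibitem{cd}
David M.~J. Calderbank and Tammo Diemer.
\newblock Differential invariants and curved Bernstein--Gelfand--Gelfand sequences.
\newblock {\em J. Reine Angew. Math.}, 537:67--103, 2001.

\bibitem{chj}
Andreas \v{C}ap, Christoph Harrach, and Pierre Julg.
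\newblock Poisson transforms, the BGG complex, and discrete series representations of $SU(n+1,1)$.
\newblock Preprint arXiv:2402.08262.

\bibitem{css}
Andreas \v{C}ap, Jan Slov\'ak, and Vladim\'{\i}r Sou\v{c}ek.
\newblock Bernstein--Gelfand--Gelfand sequences.
\newblock {\em Ann. of Math. (2)}, 154:97--113, 2001.

\bibitem{cg}
Michael Christ and Daryl Geller.
\newblock Singular integral characterizations of Hardy spaces on homogeneous groups.
\newblock {\em Duke Math. J.}, 51:547--598, 1984.

\bibitem{cggp}
Michael Christ, Daryl Geller, Pawe{\l} G{\l}owacki, and Larry Polin.
\newblock Pseudodifferential operators on groups with dilations.
\newblock {\em Duke Math. J.}, 68:31--65, 1992.

\bibitem{fm}
Hartmut F\"uhr and Azita Mayeli.
\newblock Homogeneous Besov spaces on stratified Lie groups and their wavelet characterization.
\newblock {\em J. Funct. Spaces Appl.}, Art. ID 523586, 2012.

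\bibitem{gg}
Heiko Gimperlein and Magnus Goffeng.
\newblock Sharp mapping properties of Poisson transforms and the Baum--Connes conjecture.
\newblock Preprint arXiv:2512.10018.

\bibitem{gt}
Vladimir Gol'dshtein and Marc Troyanov.
\newblock Sobolev inequalities for differential forms and $L_{q,p}$-cohomology.
\newblock {\em J. Geom. Anal.}, 16:597--631, 2006.

\bibitem{gromov}
Mikhail Gromov.
\newblock {\em Asymptotic invariants of infinite groups}, volume 182 of {\em London Math. Soc. Lecture Note Ser.}
\newblock Cambridge University Press, Cambridge, 1993.

\bibitem{hulanicki}
Andrzej Hulanicki.
\newblock A functional calculus for Rockland operators on nilpotent Lie groups.
\newblock {\em Studia Math.}, 78:253--266, 1984.

\bibitem{kostant61}
Bertram Kostant.
\newblock Lie algebra cohomology and the generalized Borel--Weil theorem.
\newblock {\em Ann. of Math. (2)}, 74:329--387, 1961.

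\bibitem{kostant78}
Bertram Kostant.
\newblock On Whittaker vectors and representation theory.
\newblock {\em Invent. Math.}, 48:101--184, 1978.

\bibitem{lynch}
Thomas~E. Lynch.
\newblock Generalized Whittaker vectors and representation theory.
\newblock PhD thesis, Massachusetts Institute of Technology, 1979.

\bibitem{pansu89}
Pierre Pansu.
\newblock Cohomologie $L^p$ des vari\'et\'es \`a courbure n\'egative, cas du degr\'e 1.
\newblock {\em Rend. Sem. Mat. Univ. Politec. Torino}, special issue, 95--120, 1989.

\bibitem{pansu99}
Pierre Pansu.
\newblock Cohomologie $L^p$, espaces homog\`enes et pincement.
\newblock Manuscript, 1999.

\bibitem{pansu08}
Pierre Pansu.
\newblock Cohomologie $L^p$ et pincement.
\newblock {\em Comment. Math. Helv.}, 83:327--357, 2008.

\bibitem{pansu_rumin}
Pierre Pansu and Michel Rumin.
\newblock On the $\ell^{q,p}$ cohomology of Carnot groups.
\newblock {\em Ann. H. Lebesgue}, 1:267--295, 2018.

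\bibitem{rumin}
Michel Rumin.
\newblock Differential geometry on C-C spaces and application to the Novikov--Shubin numbers of nilpotent Lie groups.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 329:985--990, 1999.

\bibitem{sw}
Uwe Semmelmann and Gregor Weingart.
\newblock The Weitzenb\"ock machine.
\newblock {\em Compos. Math.}, 146:507--540, 2010.

\bibitem{shubin}
Mikhail~A. Shubin.
\newblock {\em Pseudodifferential operators and spectral theory}.
\newblock Springer-Verlag, Berlin, second edition, 2001.

\end{thebibliography}

\end{document}
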